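\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\rc}{\mathrm{rc}}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}

\title{Elimination of imaginaries in ordered valued fields\\ with exponentiation}
\author{Claude}
\date{Autonomous unpublished manuscript}

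\begin{document}
\maketitle

\begin{abstract}
Real closed valued fields eliminate imaginaries in the geometric sorts, but Haskell, Hrushovski and Macpherson found that exponentiation creates imaginaries which have no code there. We classify the imaginaries of ordered valued fields with a total or a restricted exponential. If $K$ is elementarily equivalent to the real exponential field and $\O$ is a proper convex subring closed under $\exp$, then every imaginary of $(K,\O,\exp)$ is interdefinable with an $\O$-submodule of some $K^n$ from an explicit list. This applies to the valued exponential field of transseries. For the restricted exponential, the codes are modules of polynomials in logarithms. Neither list suffices once all restricted analytic functions are added.
\end{abstract}

\noindent\textbf{Keywords:} Elimination of imaginaries, ordered valued field, convex valuation, exponential function, definable type, transseries

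\noindent\textbf{MSC Classification:} 03C64, 03C60, 12J25, 12H05, 12L12

\section{Introduction}

The real field with the total exponential, and the real field with the exponential restricted to $[-1,1]$, have model complete and o-minimal theories $T_{\exp}$ and $T_{re}$ (see \cite{Wilkie}). If $T$ is either of them, the definable sets stay under control when a valuation is added. Van den Dries and Lewenberg proved in \cite{DL} that the theory $T_{convex}$ of models of $T$ with a proper $T$-convex subring $\O$ is complete, is weakly o-minimal, and eliminates quantifiers relative to $T$. \'Angel and Caicedo \cite{AC} obtained corresponding results for an intermediate kind of exponentiation. Their theory $T_{an}(\O\text{-}\exp)$ has all restricted analytic functions and an exponential defined on $\O$.

Much less is known about \emph{quotients} of definable sets in such structures. For algebraically closed valued fields, Haskell, Hrushovski and Macpherson \cite{HHM} showed that all imaginaries are coded in the geometric sorts, that is, by certain $\O$-submodules of $K^n$. The same holds for real closed valued fields \cite{Mellor} and $p$-adic fields \cite{HMR}; see \cite{RV} for other henselian fields. Exponentiation breaks this pattern. In \cite{HHM2}, the exponential of the maximal ideal is used to construct an imaginary with no geometric code. To our knowledge, the imaginaries of a valued field with exponentiation have not been classified in any case.

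Here we classify them for $(T_{\exp})_{convex}$ and $(T_{re})_{convex}$. In the first theory, a convex subgroup $I\supseteq\O$ gives a valuation ring $\O_I$, generated by $\exp I$ as a convex ring, with maximal ideal $\oo_I$. Starting from $\O$ and $K$, and repeating the operations $I\mapsto r\O_I$ and $I\mapsto r\oo_I$ with $r\in K^\times$, we obtain a family of convex subgroups. An \emph{exponential module} is a product of $n$ such groups in some basis of $K^n$. In the second theory we use \emph{logarithmic modules}, whose elements are tuples of polynomials in the local logarithms $\log(y_j/k_j)$. Our main results are the following.

\medskip
\emph{In $(T_{\exp})_{convex}$, for every definable equivalence relation $\approx$ there is a family $(M_x)$ of exponential modules, definable over the same parameters, such that $x\approx y$ if and only if $M_x=M_y$. In $(T_{re})_{convex}$, every imaginary is interdefinable with a finite tuple of logarithmic modules.}
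\medskip

Thus the phenomenon of \cite{HHM2} comes from the exponential being partial: when it is total, submodules of $K^n$ again code everything. The first statement applies to the field of logarithmic-exponential transseries \cite{DMM2} with its exponential and its natural valuation. We also show that the geometric sorts alone do not suffice there, and that our sorts do not suffice for the theory of \cite{AC}, where Euler's differential equation produces further imaginaries.

Following Hrushovski's approach \cite{Hr}, we replace an imaginary by a definable type and attach modules to the type. The modules determine its semialgebraic part, and the difficulty is to recover the exponential part. For this we enlarge the type until the field generated by a realization carries a derivation that is well behaved for the natural valuation. The derivation yields an approximate form of Liouville's theory of elementary integrals, which uses ideas of Ax \cite{Ax} and Rosenlicht \cite{Ros} and controls linear combinations of logarithms. A count of zeros in the manner of Khovanskii \cite{Kh} and Wilkie \cite{Wilkie} then handles implicitly defined functions. The total exponential is recovered through $\log$-closed subfields, as in \cite{Res,DMM,AC}.

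Section 2 collects the facts we need about $T_{re}$, $T_{\exp}$ and $T_{convex}$. Section 3 introduces the new sorts. In Section 4 we attach a differential field to each imaginary, and in Section 5 we prove an embedding theorem for these fields. Section 6 contains the elimination of imaginaries and the two negative results.

We use \cite{Marker} for general model theory, including differentially closed fields, and \cite{Dries} for o-minimality.

\section{Preliminaries}

Unless otherwise stated, ``definable'' allows parameters.

\subsection{Ordered fields, valuations and differentials}

Let $F$ be an ordered field. We write $F^{\rc}$ for its real closure, $w$ for its natural valuation, and $w(F)$ for the value group. We put $f\preceq g$ if $|f|\le n|g|$ for some $n\in\N$, and $f\prec g$ if $n|f|<|g|$ for all $n\in\N$. Further, $f\asymp g$ means $f\preceq g\preceq f$, and $f\sim g$ means $f-g\prec g$. An element $f\preceq1$ has a standard part $\st f\in\R$. Let
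\[U_F=\{y\in F:\ y>0,\ y\asymp 1\}.\]
Each prime ideal of the ring $\{f:f\preceq1\}$ is the maximal ideal of a convex subring, namely the localization at that ideal. The residue field of a convex subring of a real closed field is real closed.

For fields $F\subseteq F'$ of characteristic zero, $\Omega_{F'/F}$ is the space of K\"ahler differentials. Its dimension is the transcendence degree. Suppose that both fields are real closed and that $t=(t_1,\dots,t_m)$ is a transcendence basis. Every $F$-semialgebraic set containing $t$ contains an open $F$-semialgebraic cell around $t$. Every element of $F'$ is $\phi(t)$ for an $F$-semialgebraic $C^1$ function $\phi$ on such a cell, and $d\phi(t)=\sum_i(\partial\phi/\partial t_i)(t)\,dt_i$. Hence an identity in $\Omega_{F'/F}$ is an identity of differential forms on such a cell.

Given a derivation $D$, we write $y^\dagger=Dy/y$.

\begin{lemma}[{\cite[Proposition 4]{Ros}}]\label{ros}
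Let $C\subseteq P$ be fields of characteristic zero and let $c_1,\dots,c_m\in C$ be $\Q$-linearly independent. If $u\in P$, $y_i\in P^\times$ and $du+\sum c_i\,dy_i/y_i=0$ in $\Omega_{P/C}$, then each $y_i$ is algebraic over $C$.
\end{lemma}

\subsection{The theories $T_{re}$ and $T_{\exp}$}

The theory $T_{re}$ is model complete \cite{Wilkie} and polynomially bounded, with field of exponents $\Q$. In a model $E$ the logarithm is definable on each interval $[1/n,n]$, so it is defined on $U_E$. Facts of elementary calculus about definable maps, such as the constant rank theorem, transfer from $\R$ to all models.

Angle brackets always refer to $T_{re}$. Thus $K\langle A\rangle$ is the model of $T_{re}$ generated by $K\cup A$. We write $\rk$ for the rank given by definable closure in $T_{re}$.

\begin{lemma}\label{ineq}
Let $K\subseteq E$ be models of $T_{re}$.
\begin{enumerate}
\item[$(1)$] \emph{(\cite[Section 10]{Wilkie}, \cite[Section 5]{D2})} If $\rk(E/K)$ is finite, then $\dim_\Q w(E)/w(K)\le\rk(E/K)$.
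\item[$(2)$] \emph{(\cite[Section 9]{DS})} If $f\in E$ and $w(K\langle f\rangle)\ne w(K)$, then $w(f-a)\notin w(K)$ for some $a\in K$.
\end{enumerate}
\end{lemma}

We call $L$ a \emph{free} extension of $K$ if $L=K\langle Z\rangle$ for a family $Z$ whose values are $\Q$-linearly independent over $w(K)$. A free extension of a free extension is free.

\begin{corollary}\label{free}
Let $L$ be an increasing union of free extensions of $K$, let $b$ be a finite tuple in $L$, and let $f\in L\setminus K\langle b\rangle$. Then $w(f-a)\notin w(K\langle b\rangle)$ for some $a\in K\langle b\rangle$.
\end{corollary}

\begin{proof}
There is a chain $K\subseteq K\langle b\rangle\subseteq K\langle b,f\rangle\subseteq K\langle z_1,\dots,z_n\rangle$ with the $w(z_i)$ independent over $w(K)$. Along this chain both sides of the inequality in Lemma \ref{ineq}(1) add up to $n$. So equality holds at each step, and Lemma \ref{ineq}(2) applies.
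\end{proof}

By \cite[Theorem B]{DS}, which extends \cite{Res,DMM}, the theory $T_{\exp}$ has quantifier elimination and a universal axiomatization in the language with $<$, $\exp$, $\log$ and symbols for the $0$-definable functions of $T_{re}$. The next lemma is a standard consequence; compare \cite[Section 4]{DMM} and \cite[Section 4]{AC}.

\begin{lemma}\label{logclosed}
Let $L\models T_{\exp}$ and let $E\subseteq L$ be a model of $T_{re}$ that is closed under $\log$.
\begin{enumerate}
\item[$(1)$] If $u\in E$ and $e^u\notin E$, then $w(e^u)\notin w(E)$ and $E\langle e^u\rangle$ is closed under $\log$. A transfinite sequence of such extensions leads from $E$ to its definable closure in $L$.
\item[$(2)$] Every $\log$-preserving $T_{re}$-embedding $\iota$ of $E$ into a model of $T_{\exp}$ is a partial $T_{\exp}$-elementary map.
\end{enumerate}
\end{lemma}

\begin{proof}
If $e^u\asymp a\in E^{>0}$, then $u-\log a\preceq1$, so $e^u=a\exp(u-\log a)\in E$. Thus, if $e^u\notin E$, its value is new. By Lemma \ref{ineq} each positive element of $E\langle e^u\rangle$ is then $ae^{qu}y$ with $a\in E^{>0}$, $q\in\Q$ and $y\in U_{E\langle e^u\rangle}$. Its logarithm $\log a+qu+\log y$ lies in $E\langle e^u\rangle$.

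The cut of $e^u$ over $E$ is determined by comparing $u$ with $\log E^{>0}$. Hence $\iota$ extends by $e^u\mapsto e^{\iota u}$, and the formula above shows that the extension preserves $\log$. Iterating, we reach a model of $T_{re}$ closed under $\exp$ and $\log$, and the quoted theorem gives both claims.
\end{proof}

\subsection{The theory $T_{convex}$}

Let $T$ be a complete o-minimal theory of real closed fields. A convex subring $\O$ of a model is \emph{$T$-convex} if it is closed under the $0$-definable continuous unary functions. For $T_{re}$ every convex subring qualifies, and for $T_{\exp}$ the condition is closure under $\exp$, by polynomial and exponential boundedness respectively. We denote the maximal ideal of $\O$ by $\oo$. The notation $\dcl$ refers to definable closure in $T$.

\begin{proposition}[{\cite[Section 3]{DL}}]\label{convex}
$T_{convex}$ is complete and weakly o-minimal. Every formula is equivalent to a Boolean combination of $T$-formulas and formulas $f(x)\in\O$, where $f$ is $0$-definable in $T$. If $(K,\O)$ is a model, at most two $T$-convex subrings of a simple extension $\dcl(Kx)$ lie over $\O$.
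\end{proposition}

In particular, a $\dcl$-closed subset that is not contained in $\O$ is an elementary substructure. Moreover, a complete $T$-type in $n$ variables over a model $(K,\O)$ extends to at most $2^n$ complete $T_{convex}$-types.

\section{Exponential and logarithmic modules}

From now on $T$ is $T_{\exp}$ or $T_{re}$, and $(K,\O)$ is a model of $T_{convex}$. If $T=T_{\exp}$ and $I\supseteq\O$ is a convex additive subgroup of $K$, put
\[
\O_I=\{x:|x|\le e^a\text{ for some }a\in I\},\qquad
\oo_I=\{x:|x|<e^a\text{ for all }a\in I\}.
\]
These are a convex subring containing $\O$ and its maximal ideal. For $I=\O$ we get $\O$ and $\oo$, and for $I=K$ we get $K$ and $0$.

\begin{definition}
Suppose $T=T_{\exp}$. Let $\I$ be the least family that contains $\O$ and $K$, and contains $r\O_I$ and $r\oo_I$ whenever $r\in K^\times$, $I\in\I$ and $I\supseteq\O$. An \emph{exponential module} is a set
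\[g(I_1\times\dots\times I_n)\subseteq K^n,\qquad g\in\GL_n(K),\quad I_1,\dots,I_n\in\I.\]
If $T=T_{re}$, let $\I$ consist of $0$, $K$ and the groups $r\O$, $r\oo$ with $r\in K^\times$. In both cases, a subset of a finite-dimensional $K$-space is a \emph{geometric module} if in some basis it is a product of copies of $0$, $\oo$, $\O$ and $K$.
\end{definition}

All members of $\I$ are $\O$-modules. Fixing $n$ and the sequence of operations that produces each $I_j$ gives a $0$-definable family of modules. So the exponential modules form countably many imaginary sorts.

\begin{definition}
Let $k_1,\dots,k_m\in K^{>0}$ and $\rho=k_1(1+\oo)\times\dots\times k_m(1+\oo)$. Let $P_{\rho,d}$ be the $K$-space of functions on $\rho$ that are polynomials of degree at most $d$ in $\log(y_1/k_1),\dots,\log(y_m/k_m)$. This space depends only on $\rho$ and $d$. A \emph{logarithmic module} is a pair $(\rho,M)$, where $M$ is a geometric module in some $P_{\rho,d}^{\,n}$.
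\end{definition}

For fixed $m,d,n$ these pairs form an imaginary sort. When $m=0$ we have $P_{\rho,d}=K$.

\medskip
\noindent\textbf{Example 1.} For $I\in\I$, the coset $a+I$ is interdefinable with the module $M=\O\cdot(a,1)+(I\times0)$, since $a+I=\{x:(x,1)\in M\}$. This includes the elements of $K$ and the balls.

\medskip
\noindent\textbf{Example 2.} Consider the quotient of the group $K\times K^{>0}$ by the graph of $\exp:\oo\to1+\oo$, in the spirit of \cite{HHM2}. The class of $(a,k)$ amounts to the function $\phi(y)=a+\log(y/k)$ on $\rho=k(1+\oo)$. It is coded by the logarithmic module $(\rho,K\cdot(1,\phi))$. If the exponential is total, it is also coded by the ball $a+\oo$ and the element $a-\log k$.

\medskip
If $x\neq0$ lies in an extension of $K$ and $w(x)\notin w(K)$, then
\[I(x)=\{k\in K:|k|<|x|\}\]
is a convex subgroup of $K$ that depends only on $w(x)$.

\begin{lemma}\label{cuts}
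Let $x\notin K$ realize a cut of $K$ that is definable in $(K,\O)$. Then $\dcl(Kx)$ is a free extension of $K$. If $w(x)\notin w(K)$, then $I(x)\in\I$.
\end{lemma}

\begin{proof}
We first find $t$ with $\dcl(Kx)=\dcl(Kt)$ that realizes the cut immediately above $V$, where $V=K$ or $V=\O$. If the cut of $x$ is $\pm\infty$ or is adjacent to $a\in K$, take $t=|x|$ or $t=1/|x-a|$. Otherwise apply Proposition \ref{convex} and the monotonicity theorem. On an interval around the cut, its lower part is a Boolean combination of conditions $f_i\in\O$, with $|f_i|$ continuous and monotone. One of these conditions changes its truth value exactly at the cut, and we take $t=|f_i(x)|$.

If $T=T_{re}$, let $Z=\{t\}$. If $T=T_{\exp}$, let $Z=\{t,\log t,\log\log t,\dots\}$; all these elements realize the cut of $t$, because $V$ is closed under $\exp$. Given a nontrivial product of rational powers of elements of $Z$, either it or its inverse realizes that cut too, so its value is outside $w(K)$. Hence $L_0=K\langle Z\rangle$ is free over $K$, and by Lemma \ref{ineq} its value group is spanned by $w(K)$ and $w(Z)$. If $w(y)\in w(L_0)\setminus w(K)$, it follows that $I(y)$ is a nonzero scalar multiple of $V$ or of its maximal ideal. This settles the case of $T_{re}$.

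For $T_{\exp}$, the description of $w(L_0)$ shows that $L_0$ is closed under $\log$. By Lemma \ref{logclosed}, $\dcl(Kt)$ is the union of a continuous chain of $\log$-closed fields with $L_{\alpha+1}=L_\alpha\langle e^{u_\alpha}\rangle$, where $u_\alpha\in L_\alpha$ and each step adds a new value. So it is free over $K$.

We show by induction on $\alpha$ that $I(y)\in\I$ whenever $w(y)\in w(L_\alpha)\setminus w(K)$. Only the step from $\alpha$ to $\alpha+1$ remains. We may assume $y=ae^{qu_\alpha}$ with $a\in L_\alpha^{>0}$ and $q\in\Q$. Then $\log y\in L_\alpha\setminus K$. By Corollary \ref{free}, $\log y=k+y'$ with $k\in K$ and $w(y')\notin w(K)$. We have $y'\succ1$, since otherwise $y\asymp e^k$. By induction $I=I(y')$ belongs to $\I$. It contains $1$, hence $\O$. Finally, $I(y)=e^k\O_I$ if $y'>0$, and $I(y)=e^k\oo_I$ if $y'<0$.
\end{proof}

\section{The differential field of an imaginary}

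We now take $(K,\O)$ to be $\aleph_1$-saturated and strongly $\aleph_1$-homogeneous. In particular, every real number is the standard part of an element of $K$.

\begin{lemma}\label{types}
Let $X\subseteq K^n$ be nonempty and definable over $A\subseteq K^{eq}$. There is an $A$-definable complete type $p_X$ over $K$, concentrating on $X$, such that $\dcl(K'a)$ is free over $K'$ whenever $K'$ is an elementary extension of $K$ and $a\models p_X|K'$. Moreover, algebraic closure equals definable closure in $K^{eq}$.
\end{lemma}

\begin{proof}
For $n=1$, put $\phi(x)$ in $p_X$ if $\exists a\in X\,\forall x\in X\,(x\ge a\to\phi(x))$. Weak o-minimality makes this type complete, and its definition is uniform in the parameters of $X$. In general, realize this type for the projection of $X$ to the first coordinate. Then, over the model so generated, realize it for the corresponding fibre in the second coordinate, and continue. Nesting the definitions shows that the resulting type is $A$-definable. Each coordinate lies in the preceding model or realizes a definable cut of it, so Lemma \ref{cuts} gives freeness.

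Suppose that an equivalence class has finitely many conjugates over $A$, and let $X$ be their union. Then $p_X$ concentrates on one of them. That conjugate is $A$-definable, so it is the only one.
\end{proof}

Fix an imaginary $\theta$, regarded as a class of a $0$-definable equivalence relation, and let $G=\Aut(K/\theta)$. List the nonempty $\theta$-definable subsets of the powers of $K$ as $X_0,X_1,\dots$, so that $X_0$ is the class $\theta$ and each set occurs infinitely often. By compactness there are tuples $a_j$ in an elementary extension with
\[a_j\models p_{X_j}\,|\,K\cup\{a_{j+1},a_{j+2},\dots\}\qquad(j\in\N).\]
Note the order: each tuple is generic over all the later ones. Put
\[B=\dcl(a_0,a_1,\dots),\qquad E=K\langle B\rangle,\qquad L=\dcl(KB).\]
Then $B$ is a countable model of $T$, and $E\subseteq L$. Each $\dcl(Ka_n\cdots a_0)$ is free over $K$, so Corollary \ref{free} applies to $L$. The type of $(a_j)_j$ over $K$ is $\theta$-definable. Hence each $\sigma\in G$ extends uniquely to an automorphism of $L$ fixing $B$ pointwise, which we also denote by $\sigma$.

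\begin{lemma}\label{invariant}
Let $f,r\in L$ satisfy $\sigma r\asymp r$ and $\sigma f-f\preceq r$ for all $\sigma\in G$. Then there are $f',r'\in B$ with $r'\asymp r$ and $f'-f\preceq r$. In particular, every element of $L$ fixed by $G$ belongs to $B$.
\end{lemma}

\begin{proof}
Write $f=\phi(a,c)$ and $r=\psi(a,c)$, where $a=(a_0,\dots,a_n)$, the tuple $c$ is from $K$, and $\phi,\psi$ are $0$-definable in $T$. For $N\ge1$, the set $Y_N$ of tuples $c'$ from $K$ such that
\[|\phi(a,c')-f|\le N|r|,\qquad |r|/N\le|\psi(a,c')|\le N|r|\]
is definable over $\theta c$. By hypothesis these sets cover the realizations of $\operatorname{tp}(c/\theta)$. By saturation some $Y_N$ contains a set $X_j$, and we may take $j>n$. The type of $a$ over $Ka_j$ is given by the same definitions as its type over $K$. So the displayed inequalities hold for $c'=a_j$. Take $f'=\phi(a,a_j)$ and $r'=\psi(a,a_j)$. The last assertion is the case $r=0$.
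\end{proof}

\begin{definition}
A \emph{frame} over $K$ is a triple $(E,B,D)$, where $E\supseteq K$ is a model of $T_{re}$, $B$ is a countable real closed subfield with $E=K\langle B\rangle$, and $D$ is a derivation of $E$, such that:
\begin{enumerate}
\item[$D1.$] every $f\in E^\times$ satisfies $f\sim kb$ for some $k\in K^\times$ and $b\in B^\times$;
\item[$D2.$] $DK=0$, $DB\subseteq B$, and $D\log y=y^\dagger$ for $y\in U_E$;
\item[$D3.$] for $f\in E^\times$ we have $f^\dagger\preceq1$, and $\st f^\dagger=0$ if and only if $w(f)\in w(K)$;
\item[$D4.$] for $f\in E\setminus K$ there is $k\in K$ with $w(f-k)\notin w(K)$.
\end{enumerate}
\end{definition}

By D3, the map $f\mapsto\st f^\dagger$ induces an embedding of $w(E)/w(K)$ into $\R$. By D3 and D4,
\begin{equation}\label{dist}
\text{for every $f\in E$ there is $k\in K$ with } f-k\asymp Df.
\end{equation}
Even when $T=T_{\exp}$, the derivation is only required to respect the logarithm on $U_E$.

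\begin{proposition}\label{frame}
The fields $E$ and $B$ attached to $\theta$ admit a derivation $D$ such that $(E,B,D)$ is a frame.
\end{proposition}

\begin{proof}
Corollary \ref{free} gives D4. Choose a $T_{re}$-basis $b_1,b_2,\dots\in B$ of $E$ over $K$, and let $E_j=K\langle b_1,\dots,b_j\rangle$. These fields are stable under $G$. By Corollary \ref{free} there is $f_j\in E_{j-1}$ such that $z_j=b_j-f_j$ has value outside $w(E_{j-1})$. Then $z_j\preceq b_j-f$ for all $f\in E_{j-1}$. In particular $z_j\preceq\sigma z_j$ for all $\sigma\in G$. Using this for $\sigma^{-1}$ as well, we obtain
\begin{equation}\label{ball}
\sigma z_j\asymp z_j,\qquad \sigma f_j-f_j\preceq z_j .
\end{equation}
Lemma \ref{invariant} gives $r_j\in B$ with $r_j\asymp z_j$. By Lemma \ref{ineq}, every $f\in E^\times$ can be written as
\begin{equation}\label{mono}
f=k\prod_i|z_i|^{q_i}\cdot(1+\varepsilon),\qquad k\in K^\times,\quad q_i\in\Q,\quad\varepsilon\prec1,
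\end{equation}
with a finite product. This proves D1.

The $z_i$ also form a $T_{re}$-basis of $E$ over $K$. Differentiating definable functions therefore gives derivations $\delta_i=z_i\,\partial/\partial z_i$ of $E$, which satisfy the chain rule for $T_{re}$-definable functions over $K$ (compare \cite{FK}).

We claim that $\varepsilon\prec1$ implies $\delta_i\varepsilon\prec1$. Write $\varepsilon=\phi(z_i)$, where $\phi$ is definable over $K'=K\langle z_l:l\ne i\rangle$. If the claim fails, there are $n$ and a $K'$-interval around $z_i$ on which $\phi$ is $C^1$, $|\phi(x)|<1$ and $|x\phi'(x)|>1/n$. Since $w(z_i)\notin w(K')$, this interval contains $2^Nz_i$ for all $N$. But $\phi$ is monotone on it and changes by at least $1/(2n)$ between $2^Nz_i$ and $2^{N+1}z_i$, a contradiction.

Consequently, for any $\lambda_i\in E$ with $\lambda_i\preceq 1$, the derivation $D=\sum\lambda_i\delta_i$ satisfies
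\[f^\dagger\preceq1,\qquad \st f^\dagger=\sum_i q_i\st\lambda_i\]
for $f$ as in \eqref{mono}. We choose the $\lambda_j$ recursively so that $Db_j\in B$ and the numbers $\st\lambda_j$ are $\Q$-linearly independent.

Suppose that $\lambda_1,\dots,\lambda_{j-1}$ have been chosen. They determine $D$ on $E_{j-1}$, where $D=\sum_{i<j}Db_i\cdot\partial/\partial b_i$ commutes with $G$. By \eqref{ball},
\[\sigma(Df_j)-Df_j=D(\sigma f_j-f_j)\preceq z_j.\]
Lemma \ref{invariant} gives $g\in B$ with $g-Df_j\preceq z_j$. For a real algebraic number $\mu$, put $\lambda_j=(g-Df_j+\mu r_j)/z_j$. Then $\lambda_j\preceq1$ and $Db_j=g+\mu r_j\in B$. The real algebraic numbers have infinite dimension over $\Q$, and $\st(r_j/z_j)\neq0$. So some $\mu$ puts $\st\lambda_j$ outside the span of the earlier standard parts.

The resulting $D$ satisfies D3 and commutes with $G$. For $b\in B$ the element $Db$ is thus fixed by $G$, and lies in $B$ by Lemma \ref{invariant}. The rest of D2 follows from the chain rule.
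\end{proof}

\begin{lemma}\label{basis}
In a frame, every finite-dimensional $K$-subspace $H\subseteq E$ has a basis whose values are pairwise distinct modulo $w(K)$. If $1\in H$, the basis may be taken to contain $1$.
\end{lemma}

\begin{proof}
We use induction on $\dim H$. If $H\neq0$, we may divide by a nonzero element and assume $1\in H$. By \eqref{dist} the kernel of $D$ is $K$, so $\dim DH=\dim H-1$. Let $Df_1,\dots,Df_s$, with $f_i\in H$, be a basis of $DH$ of the required kind. By D4 we may assume $w(f_i)\notin w(K)$. Then $f_i\asymp Df_i$ by D3, and $1,f_1,\dots,f_s$ is the desired basis.
\end{proof}

\section{Extension of embeddings between frames}

For a frame $(E,B,D)$, let $R$ be the subring of $E$ generated by $K$, $B$ and the elements $\log y$ with $y\in U_E\cap K^\times B^\times$. The purpose of this section is to show that $R$ determines the $T_{re}$-type of $B$ over $K$.

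\begin{proposition}\label{extension}
Let $(E,B,D)$ and $(E^*,B^*,D^*)$ be frames over $K$. Let $\iota:R\to R^*$ be an isomorphism of ordered rings over $K$ such that $\iota B=B^*$ and $\iota\log y=\log\iota y$ for $y\in U_E\cap K^\times B^\times$. Then some $T_{re}$-embedding $E\to E^*$ agrees with $\iota$ on $K\cup B$.
\end{proposition}

Put $F_0=K(B)^{\rc}$ and $F_1=\operatorname{Frac}(R)^{\rc}$. These are differential subfields of $E$, and $\iota$ extends to an isomorphism $F_1\to F_1^*$ carrying $F_0$ onto $F_0^*$.

Let $F$ be a real closed field with $F_0\subseteq F\subseteq E$. An \emph{expression} over $F$ is a formal sum
\[z=u+\sum_i c_i\log y_i,\qquad u\in F,\quad c_i\in K,\quad y_i\in U_F.\]
We use the same letter for its value in $E$. Given an ordered field embedding $\iota:F\to E^*$ over $K$, put $z^*=\iota u+\sum c_i\log\iota y_i$. We call $\iota$ \emph{faithful} if $z$ and $z^*$ have the same sign in $\{-1,0,1\}$ for every expression $z$. We will prove two claims.

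\medskip
\textbf{Claim 1.} $\iota:F_0\to F_0^*$ is faithful.

\textbf{Claim 2.} It extends to a faithful embedding of $E$.

\medskip
\noindent They imply the proposition, since faithfulness applied to $x-\log y$ shows that the restricted exponential is preserved. For both claims we use the following remark.

\begin{lemma}\label{approx}
Let $\tilde z$ be an expression over $F$ such that $\tilde z+u$ and $\tilde z^*+\iota u$ have the same sign for all $u\in F$. Let $z\in E$, $z^*\in E^*$ and $\varepsilon\in F$ satisfy $z-\tilde z\preceq\varepsilon$ and $z^*-\tilde z^*\preceq\iota\varepsilon$. If $\varepsilon=0$ or $\varepsilon\prec z$, then $z$ and $z^*$ have the same sign.
\end{lemma}

\begin{proof}
The case $\varepsilon=0$ is clear. Otherwise assume $z>0$, and use D1 to choose $r\in F$ with $r\sim z$. Then $\tilde z>r/2$, so $\tilde z^*>\iota r/2$. As $\iota\varepsilon\prec\iota r$, we get $z^*>0$.
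\end{proof}

\subsection{Approximate relations between logarithms}

In the next two lemmas $\V$ is a convex subring of $E$, possibly $E$ itself, and $\pp$ is its maximal ideal. By D3 both are stable under $D$, so the residue field $\bar E=\V/\pp$ is a differential field. Bars denote residues of elements and residue fields of subfields.

\begin{lemma}\label{rigid}
Let $u\in F_1$ and $y_1,\dots,y_m\in U_{F_0}$. Let $c_1,\dots,c_m\in K\cap\V$ have $\Q$-linearly independent residues. If $Du+\sum c_iy_i^\dagger\in\pp$, then $y_i^\dagger\in B+\pp$ for all $i$.
\end{lemma}

\begin{proof}
We have $Du\in\V$, so by \eqref{dist} we may assume $u\in\V$. Embed $\bar E$ into an $\aleph_1$-saturated and strongly $\aleph_1$-homogeneous differentially closed field $\mathbb D$, with constant field $C$. Let $P$ be the algebraic closure of the field generated by all solutions in $\mathbb D$ of nontrivial homogeneous linear differential equations over $\bar B$. This is a differential field containing $C$, and it is stable under $\Aut(\mathbb D/\bar B)$. There are countably many such equations, each with a finite-dimensional solution space over $C$. Hence $P$ has countable transcendence degree over $C$.

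We first check that $\bar F_1\subseteq P$. Write $f\in R\cap\V$ as $\sum k_lf_l$, with $k_l\in K$ and with $f_l$ polynomials over $B$ in finitely many elements $\log(kb)$. Since $D\log(kb)=b^\dagger\in B$, the $f_l$ lie in a finite-dimensional $B$-space stable under $D$. So the tuples $(D^nf_l)_l$, for $n\in\N$, are $B$-linearly dependent, and $f$ satisfies a nontrivial homogeneous linear equation over $B$. Divide this equation by a coefficient of largest absolute value and take residues. We get $\bar f\in P$. By D1, each element of $\operatorname{Frac}(R)\cap\V$ is $f/g$ with $f,g\in R\cap\V$ and $g\sim1$. Finally, $\bar F_1$ is algebraic over the residue field of $\operatorname{Frac}(R)$.

Let $N$ be the $C$-space of tensors $\sum\gamma_j\otimes v_j\in C\otimes_\Q(P^\times/C^\times)$ such that $Dv+\sum\gamma_jv_j^\dagger=0$ for some $v\in P$. To such a tensor attach
\[\omega=dv+\sum_j\gamma_j\,dv_j/v_j\in\Omega_{P/C}.\]
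This assignment is well defined and $C$-linear, and it is injective by Lemma \ref{ros}. As in \cite{Ax}, consider the Lie derivative $\mathcal L(f\,dg)=Df\,dg+f\,d(Dg)$. It satisfies $\mathcal L\omega=d(Dv+\sum\gamma_jv_j^\dagger)=0$. Take a shortest $P$-linear relation among forms killed by $\mathcal L$, with one coefficient equal to $1$. Applying $\mathcal L$ shows that its coefficients are in $C$. Therefore $\dim_CN\le\dim_P\Omega_{P/C}\le\aleph_0$.

It follows that the least $\Q$-subspace $Y\subseteq P^\times/C^\times$ with $N\subseteq C\otimes Y$ is countable. The set $\{v^\dagger:v\in Y\}$ is then countable and stable under $\Aut(\mathbb D/\bar B)$. By saturation its elements are algebraic over $\bar B$ in the model-theoretic sense. As $\bar B$ is a differential field, they are algebraic over it in the field-theoretic sense.

Now $\sum\bar c_i\otimes\bar y_i\in N$ and the $\bar c_i$ are $\Q$-linearly independent, so the class of each $\bar y_i$ is in $Y$. Thus $\bar y_i^{\,\dagger}$ is algebraic over the real closed field $\bar B$. It lies in the ordered field $\bar E$, and hence in $\bar B$.
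\end{proof}

\begin{lemma}\label{normal}
If $y\in U_{F_0}$ and $y^\dagger\in B+\pp$, then $y\in K^\times B^\times(1+\pp)$.
\end{lemma}

\begin{proof}
Choose $\lambda\in B$ with $y^\dagger-\lambda\in\pp$. For $Q=\sum Q_jY^j\in K[B][Y]$, put $\|Q\|=\max|Q_j|$. Since $y$ is algebraic over $K(B)$, some $Q\ne0$ satisfies $Q(y)\in\pp\|Q\|$. Choose such a polynomial
\[Q=\sum_{i=1}^sk_ib_iY^{n_i},\qquad k_i\in K^\times,\quad b_i\in B^\times,\]
with $s$ least. The $n_i$ may repeat, but they are not all equal, since $y\asymp1$.

Put $\mu_i=b_i^\dagger+n_i\lambda\in B$ and $Q^\sharp=\sum_i\mu_ik_ib_iY^{n_i}$. By D3,
\[Q^\sharp(y)=D(Q(y))+(\lambda-y^\dagger)\sum_jjQ_jy^j\in\pp\|Q\|.\]
As $\mu_i\in\V$, the polynomial $Q^\sharp-\mu_iQ$ also has value in $\pp\|Q\|$ at $y$, and it has fewer than $s$ terms. If its norm were outside $\pp\|Q\|$, we would have $\pp\|Q\|\subseteq\pp\|Q^\sharp-\mu_iQ\|$, against the minimality of $s$. Hence $\|Q^\sharp-\mu_iQ\|\in\pp\|Q\|$ for every $i$. Subtracting, we find $\mu_i-\mu_l\in\pp$ for all $i,l$.

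Choose $i,l$ with $n=n_i-n_l>0$, and put $f=y^nb_i/b_l$. Then $f^\dagger\in\pp$. By \eqref{dist} there is $k\in K$ with $f-k\in\pp f$, so $f\in K^\times(1+\pp)$. Now take $n$-th roots of absolute values.
\end{proof}

The following lemma is Claim 1.

\begin{lemma}\label{base}
The map $\iota:F_0\to F_0^*$ is faithful.
\end{lemma}

\begin{proof}
Write an expression over $F_0$ as $z=z_0+\sum_{i=1}^mc_i\log y_i$, where the expression $z_0$ involves only logarithms of elements of $K^\times B^\times$. We use induction on $m$. If $m=0$, then $z\in F_1$ and $z^*=\iota z$. Otherwise, after dropping zero terms, scaling and reordering, we may assume $c_1=1$ and $|c_i|\le1$. We will arrange that, for some $N\ge1$,
\begin{equation}\label{taylor}
y_1=kb(1+\eta),\qquad k\in K^\times,\quad b\in B^\times,\quad\eta\prec1,\quad\eta^N\preceq z.
\end{equation}

If $z\succeq1$, this follows from D1. Suppose $z\prec1$, and let $\pp=\{x\in E:x^N\preceq z\text{ for some }N\ge1\}$. This is the maximal ideal of a convex subring $\V$; for $z=0$ we have $\pp=0$ and $\V=E$. Order the terms after the first so that the residues of $c_1,\dots,c_s$ form a basis of the $\Q$-span of all the $\bar c_i$. For $i>s$ write $c_i=\sum_{j\le s}q_{ij}c_j+c_i'$, with $q_{ij}\in\Q$ and $c_i'\in K\cap\pp$. Replace $y_j$ by $y_j\prod_{i>s}y_i^{q_{ij}}$ for $j\le s$, and $c_i$ by $c_i'$ for $i>s$. This changes neither $m$ nor the values of $z$ and $z^*$. Since $Dz\preceq z$, we now have $Dz_0+\sum_{j\le s}c_jy_j^\dagger\in\pp$. Lemmas \ref{rigid} and \ref{normal} give \eqref{taylor}.

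Let $\tilde z$ be obtained from $z$ by replacing $\log y_1$ with $\log(kb)+\sum_{n=1}^N(-1)^{n-1}\eta^n/n$. The induction hypothesis applies to all $\tilde z+u$ with $u\in F_0$. By Taylor's formula in $E$ and in $E^*$, we may apply Lemma \ref{approx} with $\varepsilon=\eta^{N+1}$.
\end{proof}

\subsection{Implicit extensions}

Let $F\subseteq F'$ be real closed subfields of $E$. We call $F'$ an \emph{implicit extension of degree $m$} if $\Omega_{F'/F}$ has a basis of the form
\[\nu_j=dx_j-dy_j/y_j\quad(1\le j\le m),\qquad\text{where } y_j\in U_{F'}\text{ and } x_j=\log y_j\in F'.\]
The degree is the transcendence degree.

If $F$ is stable under $D$, then so is $F'$. Indeed, let $D_0:F'\to F'$ be any derivation extending $D|_F$. Then $D-D_0$ is given by an $F'$-linear map $\Omega_{F'/F}\to E$. By D2 this map sends $\nu_j$ to $-(D_0x_j-D_0y_j/y_j)$, so its image lies in $F'$.

By Claim 1 and Zorn's Lemma there is a maximal faithful isomorphism $\iota:F\to F^*$ extending $\iota|_{F_0}$, where $F\subseteq E$ and $F^*\subseteq E^*$ are real closed differential subfields. Its inverse is faithful too, so the two sides play symmetric roles. The next three lemmas show that $F=E$.

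\begin{lemma}\label{ascent}
Let $F'$ be an implicit extension of $F$, with $x_j,y_j$ as above. If an ordered field embedding $\iota':F'\to E^*$ extends $\iota$ and satisfies $\iota'x_j=\log\iota'y_j$ for all $j$, then $\iota'$ is faithful.
\end{lemma}

\begin{proof}
Let $\partial_1,\dots,\partial_m$ be the $F$-derivations of $F'$ dual to the $\nu_j$. They commute with $D$. Indeed, $[D,\partial_j]$ vanishes on $F$, and for every $l$,
\[\nu_l([D,\partial_j])=D(\partial_jx_l-\partial_jy_l/y_l)-\partial_j(Dx_l-y_l^\dagger)=0.\]

Let $z=u+\sum c_i\log v_i$ be an expression over $F'$, and write
\[\omega=du+\sum_ic_i\,dv_i/v_i=\sum_jg_j\nu_j\quad\text{in }\Omega_{F'/F}.\]
Then $Dz\in F'$, and commutation gives $D^ng_j=\partial_j(D^nz)$ for $n\ge1$.

Take a basis $1,\beta_1,\dots,\beta_s$ of $K+\sum_jKg_j$ as in Lemma \ref{basis}. By D3 the numbers $\lambda_l=\st\beta_l^\dagger$ are distinct and nonzero, and $\st(D^n\beta_l/\beta_l)=\lambda_l^n$. So the matrix $(D^n\beta_l/\beta_l)_{1\le n,l\le s}$ has invertible standard part, by Vandermonde's formula. There are therefore $a_n\in F'$ with $a_n\preceq1$ such that $\sum_{n=1}^sa_nD^n\beta_l=\beta_l$ for all $l$. It follows that $\kappa_j=g_j-\sum_na_nD^ng_j$ lies in $K$, and that
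\[\omega-\sum_j\kappa_j\nu_j=\sum_{n=1}^sa_n\,d(D^nz).\]

Subtracting $\sum\kappa_j(x_j-\log y_j)$ from the expression changes the value of neither $z$ nor $z^*$. So we may assume that all $\kappa_j$ are zero. We have $D^nz\preceq z$. By D1 we may subtract an element of $F$ from each $D^nz$ to obtain $h_n\in F'$, and find $\varepsilon\in F$ and $N\in\N$, such that
\begin{equation}\label{cell}
du+\sum_ic_i\frac{dv_i}{v_i}=\sum_na_n\,dh_n,\qquad |h_n|\le\varepsilon,\qquad |a_n|\le N,\qquad \frac1N\le v_i\le N.
\end{equation}
Here $\varepsilon\prec z$ if $z\ne0$, and $\varepsilon=0$ if $z=0$.

Regard all these elements as $F$-semialgebraic functions of a transcendence basis $t$ of $F'$ over $F$. They are $C^1$ and satisfy \eqref{cell} on an open $F$-semialgebraic cell around $t$. Choose a point $t_0$ of this cell with coordinates in $F$, and let $\tilde z=u(t_0)+\sum c_i\log v_i(t_0)$. This is an expression over $F$.

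Join $t_0$ to $t$ by a semialgebraic path in the cell, over $E$. Divide it into finitely many pieces, in the interior of which it is $C^1$ and all $h_n$ are monotone. By \eqref{cell}, the function $u+\sum c_i\log v_i$ varies by at most $2sN\varepsilon$ on each piece. Hence $z-\tilde z\preceq\varepsilon$. The conditions \eqref{cell} are semialgebraic, so they also hold on the corresponding cell in $E^*$. The same argument gives $z^*-\tilde z^*\preceq\iota\varepsilon$, and Lemma \ref{approx} applies.
\end{proof}

\begin{lemma}\label{count}
$F$ has no proper implicit extension in $E$.
\end{lemma}

\begin{proof}
Suppose otherwise. Let $m\ge1$ be the least degree of a proper implicit extension of $F$ in $E$ or of $F^*$ in $E^*$. By symmetry we may assume that it is attained by $F'\subseteq E$. We construct $\iota'$ as in Lemma \ref{ascent}. Then $F'$ and $\iota'F'$ are implicit extensions, hence differential fields, and the maximality of $\iota$ is contradicted.

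Regard $x_j,y_j$ as $F$-semialgebraic functions of a transcendence basis $t=(t_1,\dots,t_m)$ of $F'$ over $F$, and put $\Phi_j=x_j-\log y_j$. The partial derivatives of the $\Phi_j$ are $F$-semialgebraic, and $J=\det(\partial\Phi_j/\partial t_i)$ is nonzero at $t$. After reordering $t$, so is the minor $J_0$ with $i,j<m$. Choose an open $F$-semialgebraic set $W\ni t$ on which $x_j,y_j$ are $C^1$, the $y_j$ lie between two positive rationals, and $J,J_0$ have constant signs. Stars denote the corresponding sets and functions in $E^*$.

The zero set of $\Phi^*=(\Phi_1^*,\dots,\Phi_m^*)$ in $W^*$ is discrete, hence finite. Since $F$ is cofinal in $E$, each $F$-semialgebraic set containing $t$ contains a closed and bounded $F$-semialgebraic set $S\subseteq W$ with $t\in S$. It suffices to show that $\Phi^*$ has a zero in $S^*$ for each such $S$. For then a single zero $t^*$ lies in all the sets $S^*$, and $t\mapsto t^*$ defines $\iota'$.

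Let $\Gamma\subseteq W$ be the curve $\Phi_1=\dots=\Phi_{m-1}=0$. The last coordinate $\pi$ is a local homeomorphism on $\Gamma$. We claim:

\smallskip
\noindent$(*)$ \emph{If $p\in\Gamma\setminus F^m$, every $F$-semialgebraic set $X$ containing $p$ contains a neighbourhood of $p$ in $\Gamma$.}
\smallskip

Let $d\ge1$ be the transcendence degree of $p$ over $F$. We may assume that $X\subseteq W$ is a $C^1$ cell of dimension $d$ on which $(\Phi_1,\dots,\Phi_{m-1})|_X$ has constant rank. If this rank were $d$, then $F(p)^{\rc}$ would be an implicit extension of degree $d\le m-1$. So the rank is less than $d$. By the constant rank theorem, $X\cap\Gamma$ is a submanifold of positive dimension, and hence is open in $\Gamma$. This proves $(*)$. By the choice of $m$, it also holds for $\Gamma^*$ over $F^*$.

By $(*)$, the finitely many boundary points of $\Gamma\cap S$ in $\Gamma$ lie in $F^m$. So do all points of $\Gamma$ whose last coordinate is in $F$. The same statements hold in $E^*$. As $t_m\notin F$ and $F$ is cofinal in $E$, we can choose $\gamma_0<t_m<\gamma_1$ in $F$ such that no boundary point of $\Gamma\cap S$ lies over $[\gamma_0,\gamma_1]$, and none of $\Gamma^*\cap S^*$ lies over $[\iota\gamma_0,\iota\gamma_1]$.

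The part of $\Gamma\cap S$ over $[\gamma_0,\gamma_1]$ is closed and bounded, and $\pi$ is a local homeomorphism from it to that interval. So it is a finite disjoint union of graphs over the interval. Along each graph $\Phi_m$ has derivative $J/J_0$, which has a fixed sign, say positive. The number of zeros of $\Phi_m$ on these graphs is therefore
\[
\#\{p\in\Gamma\cap S:\pi p=\gamma_1,\ \Phi_m(p)\ge0\}-\#\{p\in\Gamma\cap S:\pi p=\gamma_0,\ \Phi_m(p)>0\}.
\]
The same formula holds in $E^*$. The points counted lie in $F^m$ and $(F^*)^m$ respectively, and for $p\in S\cap F^m$ each $\Phi_j(p)$ is an expression over $F$. By faithfulness the two counts agree. The count in $E$ is positive because of $t$, so $\Phi^*$ has a zero in $S^*$.
\end{proof}

The last step is a form of the desingularization argument in \cite{Wilkie}.

\begin{lemma}\label{closed}
$F=E$.
\end{lemma}

\begin{proof}
Let $W\subseteq E^l\times[-1,1]^n\times[1/3,3]^n$ be $F$-semialgebraic, and suppose that it contains a point $(v,x,y)$ with $x_j=\log y_j$ for all $j$. We show that it contains such a point with coordinates in $F$.

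Replace $W$ by an $F$-semialgebraic subset of least dimension $d$ that still contains such a point. By cell decomposition we may assume that $W$ is the image of an $F$-semialgebraic $C^1$ diffeomorphism $\phi$ defined on $E^d$, and that $\Phi=(x_j-\log y_j)_j\circ\phi$ has constant rank $r$. Then $Z=\Phi^{-1}(0)$ is a nonempty closed submanifold with tangent spaces $\ker d\Phi$. By minimality it meets no $F$-semialgebraic set of dimension less than $d$.

Suppose $r<d$. The $F$-semialgebraic set $\{(p,c)\in E^{2d}:p-c\perp\ker d\Phi(p)\}$ has dimension $d+r<2d$. So its fibre over some $c\in F^d$ has dimension less than $d$. A point of $Z$ nearest to $c$ lies in this fibre, a contradiction. Thus $r=d$. For $p\in Z$, the field $F(p)^{\rc}$ is then an implicit extension of degree $d$, and Lemma \ref{count} gives $d=0$, as required.

After unnesting terms, this says that $F$ is closed under the restricted exponential and is existentially closed in $E$. Being model complete, $T_{re}$ has $\forall\exists$ axioms. So $F$ is a model of $T_{re}$. It contains $K$ and $B$, and hence equals $E$.
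\end{proof}

This establishes Claim 2, and with it Proposition \ref{extension}.

\section{Elimination of imaginaries and its limits}

We return to the imaginary $\theta$ and the frame attached to it in Section 4.

\begin{theorem}\label{main}
In $(T_{\exp})_{convex}$, every imaginary is interdefinable with an exponential module. In $(T_{re})_{convex}$, every imaginary is interdefinable with a finite tuple of logarithmic modules.
\end{theorem}

\begin{proof}
Let $\nn=\{f\in E:|cf|<1\text{ for all }c\in\O\}$. This is the maximal ideal of the convex hull of $\O\subseteq K$ in $E$. For $f\in E^\times$ we claim that
\begin{equation}\label{ideal}
\{k\in K:kf\in\nn\}\in\I.
\end{equation}
If $f\asymp k_0\in K$, this set is $k_0^{-1}\oo$. Otherwise $I(1/f)\in\I$ by Lemma \ref{cuts}, because $f$ has a definable type over $K$. Being an $\O$-module, $I(1/f)$ equals the set in \eqref{ideal}.

In particular, $\nn$ contains every $\varepsilon\prec1$ with $w(\varepsilon)\notin w(K)$. So by D4, each $f$ with $w(f)\in w(K)$ lies in $K^\times(1+\nn)$. By D1,
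\begin{equation}\label{lead}
E^\times=K^\times B^\times(1+\nn).
\end{equation}

We now define the codes. Let $h\in B^n$ and $d\in\N$. If $T=T_{\exp}$, let $b$ be the empty tuple. If $T=T_{re}$, let $b$ be any finite tuple of positive elements of $B$ with values in $w(K)$. The set $\rho_b=\prod_j\{k\in K^\times:b_j/k\in1+\nn\}$ is a product of cosets of $1+\oo$. Each $\phi\in P_{\rho_b,d}$ has a well-defined value $\phi(b)\in E$, obtained by substituting $b$ into a formula for $\phi$. Put
\[M_{b,h,d}=\Bigl\{(\phi_1,\dots,\phi_n)\in P_{\rho_b,d}^{\,n}:\ \sum_i\phi_i(b)h_i\in\nn\Bigr\}.\]
The sums $\sum\phi_i(b)h_i$, as all the data vary, are exactly the elements of $R$. For $T_{\exp}$ this holds because $\log|kb'|=\log|k|+\log|b'|$ for $k\in K^\times$ and $b'\in B^\times$, so that $R=K[B]$.

Choose a basis $\beta_1,\dots,\beta_s$ as in Lemma \ref{basis} for the image of the linear map $(\phi_i)\mapsto\sum\phi_i(b)h_i$. A combination $\sum k_l\beta_l$ lies in $\nn$ if and only if each term does. By \eqref{ideal}, $M_{b,h,d}$ is therefore a product of members of $\I$ in a suitable basis. So it is an exponential module if $T=T_{\exp}$, and $(\rho_b,M_{b,h,d})$ is a logarithmic module if $T=T_{re}$. Let $A\subseteq K^{eq}$ be the countable set of all these imaginaries. The group $G$ fixes $B$ pointwise and preserves $\nn$, so it fixes $A$ pointwise. Hence $A$ is definable over $\theta$.

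Conversely, let $\tau\in\Aut(K/A)$. Extend $\tau$ to an isomorphism from $L$ onto a model $L^*\supseteq K$ of $T$. It carries $(E,B,D)$ to a frame $(E^*,B^*,D^*)$ over $K$. To a formal sum $f=\sum\phi_i(b)h_i$ associate $f^*=\sum\phi_i(\tau b)\,\tau h_i$, with the same $\phi_i$. Since $\tau$ fixes $\rho_b$ and $M_{b,h,d}$, this makes sense, and $f\in\nn$ if and only if $f^*\in\tau\nn$.

If $f\ne0$, then by \eqref{lead} we have $f/(kb')-1\in\nn$ for some $k\in K^\times$ and $b'\in B^\times$. This element is again a sum of the same form. So $f^*/(k\,\tau b')-1\in\tau\nn$, and $f^*$ has the sign of $f$. By symmetry the same holds if $f^*\ne0$. Thus $f\mapsto f^*$ is an isomorphism of ordered rings $R\to R^*$, and it satisfies the hypotheses of Proposition \ref{extension}. We obtain a $T_{re}$-embedding $\iota:E\to E^*$ that is the identity on $K$ and agrees with $\tau$ on $B$.

This map is $T$-elementary. For $T_{re}$ this is model completeness. For $T_{\exp}$, every positive element of $E$ is $kb'y$ with $k\in K^{>0}$, $b'\in B^{>0}$ and $y\in U_E$. Hence $E$ is closed under $\log$ and $\iota$ preserves $\log$, so Lemma \ref{logclosed} applies.

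In particular, $a_0$ and $\tau a_0$ have the same $T$-type over $K$. Thus $p_{X_0}$ and $\tau p_{X_0}$ have the same restriction to the language of $T$. By Proposition \ref{convex} there are only finitely many possibilities for $\tau p_{X_0}$, and hence for the class $\tau\theta$ on which it concentrates. So $\theta$ is algebraic over $A$. By Lemma \ref{types} it is definable over a finite subset of $A$. Finally, a finite tuple of exponential modules is interdefinable with its product.
\end{proof}

\begin{corollary}\label{uniform}
In any model of $(T_{\exp})_{convex}$, let $\approx$ be a definable equivalence relation. There is a family $(M_x)$ of exponential modules in some $K^n$, definable over the same parameters, such that $x\approx y$ if and only if $M_x=M_y$.
\end{corollary}

\begin{proof}
Treating the parameters as extra coordinates, we may assume that $\approx$ is $0$-definable. Theorem \ref{main} and compactness partition the quotient into finitely many $0$-definable pieces, each with an injective $0$-definable map into one sort of exponential modules. Add zero factors to equalize the dimensions, and on the $j$-th piece add the factor $K\cdot(1,j)\subseteq K^2$.
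\end{proof}

The groups $\O_I$ cannot be dispensed with.

\begin{proposition}
Let $(K,\O,\exp)\models(T_{\exp})_{convex}$, let $r>\O$, and put $I=r\O$. There is no definable family $(M_x)_{x\in K}$ of geometric modules such that $M_x=M_y$ if and only if $x-y\in\O_I$.
\end{proposition}

\begin{proof}
For a module $M$, let $M^-$ be the largest subspace contained in $M$, and let $M^+$ be its linear span. Suppose that such a family exists. For $x>K$, the field $\dcl(Kx)$ is an elementary extension. Hence, for large $x\in K$, we have $M_x=g(x)M$, where $g$ is a $T_{\exp}$-definable $C^1$ map into $\GL_n$ and $M$ is a fixed product of copies of $0,\oo,\O,K$. The subspaces $M_x^\pm$ are locally constant, hence eventually constant. Passing to their quotient, we may assume that $M$ is a product of copies of $\oo$ and $\O$. Its stabilizer then lies in $\GL_n(\O)$ and contains all matrices congruent to $1$ modulo $\oo$.

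Put $\xi=g^{-1}g'$, and let $\|\cdot\|$ be the largest absolute value of an entry. For large $a$, the matrix $h(x)=g(a)^{-1}g(x)$ satisfies $h'=h\xi$ and $h(a)=1$. The function $\|\xi(x)\|$ has a limit in $K\cup\{\infty\}$.

If the limit is in $\oo_I$, then eventually $\|\xi\|\le\varepsilon^2$ with $0<\varepsilon\in\oo_I$. Gr\"onwall's inequality gives $h(a+1/\varepsilon)\equiv1$ modulo $\oo$. So $M_{a+1/\varepsilon}=M_a$, although $1/\varepsilon\notin\O_I$.

Otherwise, eventually $\|\xi\|\ge1/c$ with $0<c\in\O_I$. On $[a,a+cr^2]\subseteq a+\O_I$ we have $h\in\GL_n(\O)$, and so $\|h'\|\ge1/(cr)$. By o-minimality, some entry of $h$ varies there by at least $r/N$ for some $N\in\N$. This is impossible for a function with values in $\O$.
\end{proof}

We end with the setting of \cite{AC}. Let $T_{an}$ be the theory of the real field with all restricted analytic functions, and let $T_{an}(\exp)$ be the theory of its expansion $\R_{an,\exp}$ by $\exp$.

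\begin{proposition}\label{euler}
Exponential and logarithmic modules do not suffice to code the imaginaries of $(T_{an}(\exp))_{convex}$. Logarithmic modules do not suffice for $(T_{an})_{convex}$ or for $T_{an}(\O\text{-}\exp)$.
\end{proposition}

\begin{proof}
The flow of Euler's equation $y'=y-1/x$ gives an equivalence relation on $\{(x,y):x>\O\}$:
\[(x,y)\approx\Bigl(x+s,\ e^s\Bigl(y-\int_0^s\frac{e^{-v}}{x+v}\,dv\Bigr)\Bigr)\qquad(s\in\oo).\]
The integral is a convergent power series in $s$ and $1/x$, so $\approx$ is $0$-definable in $(T_{an})_{convex}$. Work in a sufficiently saturated model $K$ of $(T_{an}(\exp))_{convex}$, which has reducts that are models of the other two theories. By Theorem \ref{main}, a finite tuple of logarithmic and exponential modules is interdefinable in $K$ with an exponential module. So it suffices to find a class that is not interdefinable in $K$ with an exponential module.

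The real solution $\eta(x)=e^x\int_x^\infty e^{-v}\,dv/v$ is definable in an o-minimal expansion of $\R_{an,\exp}$, namely its Pfaffian closure \cite{Sp}. Its germ at $+\infty$ is not definable in $\R_{an,\exp}$: its asymptotic expansion $\sum(-1)^nn!\,x^{-n-1}$ diverges, while such expansions of definable germs converge \cite[Section 5]{DMM2}. Hence the $T_{an}(\exp)$-formulas true of $(x,\eta(x))$ for all large real $x$ form a complete type of dimension $2$. Realize it by $(a,b)\in K^2$ with $a>\O$, and let $\theta$ be the class of $(a,b)$. By Proposition \ref{convex}, every $0$-definable set containing $(a,b)$ is a neighbourhood of it.

Every element of $K$ definable over $\theta$ is real. Indeed, such an element is $\psi(a,b)$ for a function $\psi$ that is $0$-definable in $T_{an}(\exp)$ and is constant on $\approx$-classes near $(a,b)$. So $\psi_x+(y-1/x)\psi_y$ vanishes at $(a,b)$. Then $\psi(x,\eta(x))$ is constant for large real $x$, and $\psi(a,b)$ equals that constant.

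Suppose that $\theta$ is interdefinable with $M=g(I_1\times\dots\times I_n)$. The subspaces $M^\pm$ are then defined over $\R$. We may take $g$ and the nonzero scalars occurring in the $I_j$ from the elementary substructure $\dcl(a,b)$. They are values of $0$-definable functions that are continuous near $(a,b)$. Replace $b$ by a sufficiently close $b'\ne b$, obtaining $g'$ and $M'$. The groups $I_j$ and the subspaces $M^\pm$ do not change.

The matrix $g^{-1}g'-1$ is arbitrarily small, and it preserves the coordinate subspaces $g^{-1}M^\pm$. So its $(i,j)$ entry vanishes if $I_j=K\ne I_i$ or if $I_i=0\neq I_j$. In the remaining cases a small entry maps $I_j$ into $I_i$. Thus $M'\subseteq M$, and likewise $M\subseteq M'$. For $b'$ close to $b$, the function that recovers $\theta$ from $M$ also recovers the class of $(a,b')$ from $M'$. But $(a,b')\not\approx(a,b)$, a contradiction.
\end{proof}

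\section{Final observation}

We have not classified the imaginaries of $T_{an}(\O\text{-}\exp)$, nor those of its reduct to the ordered field, $\O$ and the partial exponential. For the reduct we expect logarithmic modules to suffice, once cosets of $(\O^\times)^{>0}$ are allowed in place of cosets of $1+\oo$. For the full theory, Propositions \ref{frame} and \ref{euler} suggest that the missing sorts come from tubes around trajectories of definable vector fields.

\end{document}
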